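\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{mathpazo}
\usepackage{mathrsfs}
\usepackage{amssymb, amsmath}
\usepackage{enumitem}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\sO}{\mathscr O}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\se}{\subseteq}
\newcommand{\inv}{^{-1}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{scholium}[thm]{Scholium}
\newtheorem{question}[thm]{Question}
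\newtheorem{problem}[thm]{Problem}

\begin{document}

\title[Compact paradoxical sets]{Compact paradoxical sets in the plane and in Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non-empty compact subset of the Euclidean plane that can be cut into finitely many Borel pieces and reassembled by rigid motions into two copies of itself. Thus the invariant measure sought by Banach and Ulam in Problem~2 of the Scottish Book can fail to exist within Euclidean space, in every dimension above one. We also answer the second question of that problem.

For a connected Lie group whose Lie algebra has no compact simple ideal, we prove that such compact sets exist exactly when the underlying abstract group lacks Monod's fixed-point property for cones, that is, exactly when it is not nilpotent.
\end{abstract}

\maketitle

\section{Introduction and results}
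\begin{flushright}
\begin{minipage}[t]{0.6\linewidth}\itshape\small
The whole is greater than the part.
\begin{flushright}
\upshape\small
Euclid, \emph{Elements}, Book~I, Common Notion~5
\end{flushright}
\end{minipage}
\end{flushright}

\subsection{About paradoxes}
Throughout this article, the situation is as follows.

\smallskip
\begin{center}
A group $G$ acts by homeomorphisms on a locally compact second countable Hausdorff space $\Omega$.
\end{center}

\smallskip
The two cases of interest are groups of isometries, and Lie groups acting on themselves by left translation.

\begin{defn}
A \textbf{rearrangement} of a Borel set $A\se\Omega$ is an injective map $A\to\Omega$ which agrees with an element of $G$ on each piece of some finite Borel partition of $A$. The set $A$ is \textbf{Borel paradoxical} if it is non-empty and has two rearrangements whose images are disjoint subsets of $A$.

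An \textbf{invariant measure on $A$} is a finitely additive probability measure $\mu$ on the Borel subsets of $A$ such that $\mu(gB)=\mu(B)$ whenever $g\in G$ and $B, gB\se A$.
\end{defn}

A Borel paradoxical set has no invariant measure. The two images can always be made to partition $A$ (Lemma~\ref{lem:onto}), so that $A$ really is reassembled into two copies of itself.

\medskip
The classical paradoxes of Euclidean geometry are of two kinds.

\begin{enumerate}[label=(\Roman*)]
\item The set is compact, but the pieces are not measurable. The Banach--Tarski paradox is the model, and it requires three dimensions.
\item The pieces are explicit, but the set is not compact. The model is the countable planar set of Mazurkiewicz and Sierpi\'nski~\cite{MS}; Just~\cite{Just} found a bounded example in 1988.
\end{enumerate}

We shall see that a compact set and Borel pieces can be had together, already in the plane.

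\subsection{Compact is not enough}
In 1935, Banach and Ulam entered two questions in the Scottish Book as Problem~2 \cite{Scottish}. Here $E$ is a non-empty compact metric space, and two subsets are \emph{congruent} if they are isometric.

\begin{enumerate}[label=(\alph*)]
\item Does $E$ always carry a finitely additive probability measure for which congruent Borel sets have the same measure?\label{pt:a}
\item Can $E$ be partitioned into $n$ congruent copies of a Borel set and also into $m\neq n$ congruent copies of the same set?\label{pt:b}
\end{enumerate}

There is good evidence for a positive answer to~\ref{pt:a}. Mycielski~\cite{Mycielski} constructed on every such $E$ a Borel probability measure for which congruent \emph{open} sets have the same measure. Davies and Ostaszewski~\cite{DO} gave a positive answer for countable $E$. The answer is also positive as soon as some Hausdorff measure of $E$ is positive and finite. See~\cite{BB}, \cite{TW} for more on this problem.

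\begin{thm}\label{thm:plane}
The Euclidean plane contains a compact set $X$ which is Borel paradoxical under the group of orientation-preserving isometries.
\end{thm}

To our knowledge, no non-empty compact paradoxical subset of the plane has appeared in the literature, even with arbitrary pieces. On the line, every non-empty set has an invariant measure; this classical fact is recalled below. Therefore the Euclidean case of~\ref{pt:a} is settled in all dimensions.

\begin{cor}\label{cor:dim}
Let $d\geq 1$. Question~\ref{pt:a} has a positive answer for all non-empty compact subsets of $\RR^d$ if and only if $d=1$.
\end{cor}

The answer to~\ref{pt:b} is that it can happen.

\begin{cor}\label{cor:b}
There exist a compact metric space $E$, a non-empty Borel set $A\se E$ and an integer $k\geq 2$ such that, for every $n$ with $k\leq n\leq 2k$, the space $E$ can be partitioned into $n$ Borel sets congruent to $A$.
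\end{cor}

\begin{rem}
A recent preprint of Tomkowicz~\cite{Tom26} announces a positive answer to~\ref{pt:a} for all compact metric spaces. That statement is incompatible with Theorem~\ref{thm:plane}. We do not analyse that preprint here. Our proof is contained in Sections~\ref{sec:dom} and~\ref{sec:plane}, and its only outside ingredient is Kronecker's approximation theorem.
\end{rem}

\subsection{Cones and domination}\label{sec:cones}
We use the language of Monod's theory of fixed points in convex cones~\cite{Monod}. In his terminology, a function $f\geq 0$ \textbf{$G$-dominates} a function $f'$ if $|f'|$ is bounded by a finite sum of translates of $f$. Accordingly, we say that a set $A$ \textbf{dominates} a set $B$ if finitely many translates of $A$ cover $B$.

A group has the \textbf{fixed-point property for cones} if it fixes a non-zero point whenever it is represented on a weakly complete proper convex cone in a locally convex space, subject to two conditions: some non-zero orbit in the cone is bounded, and some continuous linear form $G$-dominates all others. We shall use two of Monod's results, both about abstract groups.

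\begin{enumerate}[label=(M\arabic*)]
\item $G$ has this property if and only if, for each non-zero bounded $f\geq 0$ on $G$, the space of functions $G$-dominated by $f$ carries an invariant positive linear form taking the value~$1$ at $f$ \cite[Thm.~7]{Monod}.\label{M1}
\item The property passes to central extensions and from subgroups of finite index to the whole group \cite[Thm.~8]{Monod}. In particular, virtually nilpotent groups have it.\label{M2}
\end{enumerate}

For instance, the isometry group of the line is virtually abelian. Applying~\ref{M1} to $f(g)=\one_A(g0)$ gives an invariant measure on any non-empty $A\se\RR$. Since isometries between subsets of $\RR$ extend to $\RR$, this is the case $d=1$ of Corollary~\ref{cor:dim}.

\medskip
In general, an invariant measure on $A$ is a suitably normalised fixed point in a cone, namely the cone of positive linear forms on the Borel functions $G$-dominated by $\one_A$. As in~\cite{Monod}, one can look at this cone instead of $A$. \emph{Two sets that dominate each other have the same cone}, although one of them may be compact and the other not.

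It therefore suffices to find a relatively compact paradoxical set that dominates its own closure. We shall grow such a set along a tree, starting from a compact seed. All branches are steered towards a limit set $Z$ that is fixed \emph{before} the seed is chosen. The seed is then taken to be a copy of $Z$.

\subsection{A paradox without cutting}
A function $f\geq 0$ has the \emph{translate property} if no non-negative linear combination of its translates has a negative sum of coefficients; see~\cite{Rosenblatt} and~\cite[\S\,1]{Monod}. (Here ``non-negative'' refers to the resulting function.) Lebesgue integration shows that this holds for all non-zero continuous $f\geq 0$ of compact support in the plane. It fails for the indicator function of our compact set.

\begin{thm}\label{thm:translate}
Let $X$ be as in Theorem~\ref{thm:plane}. There are $N\geq 1$ and congruent copies $X_1,\ldots,X_{3N}$ of $X$ in the plane, not necessarily distinct, such that
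$$\sum_{j=1}^{2N}\one_{X_j}\ \leq\ \sum_{j=2N+1}^{3N}\one_{X_j}.$$
Consequently, no finitely additive probability measure on the algebra generated by the closed subsets of $X$ gives the same measure to all pairs of congruent closed sets.
\end{thm}

Thus Mycielski's theorem becomes false if \emph{open} is replaced by \emph{closed}.

\subsection{Lie groups}
The fixed-point property for cones involves all bounded functions on a group and ignores any topology. For a large class of Lie groups, including all connected solvable ones, it turns out to be detected by compact sets and Borel pieces.

\begin{thm}\label{thm:Lie}
Let $G$ be a connected Lie group, acting on itself by left translation. Assume that its Lie algebra has no compact simple ideal. Then the following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item As an abstract group, $G$ has the fixed-point property for cones.\label{pt:FPC}
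\item Every non-empty compact subset of $G$ has an invariant measure.\label{pt:meas}
\item No compact subset of $G$ is Borel paradoxical.\label{pt:para}
\item $G$ is nilpotent.\label{pt:nil}
\end{enumerate}
\end{thm}

The solvable factor $AN$ of an Iwasawa decomposition is not nilpotent, and it acts simply transitively on the associated symmetric space. Hence:

\begin{cor}
Every Riemannian symmetric space of non-compact type, and in particular the hyperbolic plane, contains a compact set which is Borel paradoxical under isometries.\qed
\end{cor}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Sets that dominate their closure}\label{sec:dom}
We start with two standard manipulations. Note that rearrangements send Borel sets to Borel sets, and that a composition of rearrangements is a rearrangement.

\begin{lem}\label{lem:onto}
A Borel paradoxical set $A$ has two rearrangements whose images partition $A$.
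\end{lem}

\begin{proof}
Let $f_0,f_1$ be rearrangements of $A$ with disjoint images in $A$. Put $B=A\setminus(f_0A\cup f_1A)$ and $B'=\bigcup_{n\geq 0}f_1^nB$, so that $B'=B\sqcup f_1B'$. Redefine $f_1$ to be the identity on $B'$. The result is a rearrangement with image $B\cup f_1A=A\setminus f_0A$.
\end{proof}

The next lemma is the counterpart, for paradoxes, of the equality of cones noted in Section~\ref{sec:cones}.

\begin{lem}\label{lem:dom}
Let $U\se X$ be Borel sets. If $U$ is Borel paradoxical and dominates $X$, then $X$ is Borel paradoxical.
\end{lem}

\begin{proof}
Partition $X$ into Borel sets $X_1,\ldots,X_n$ with $X_j\se g_jU$ for some $g_j\in G$. Taking all compositions of a fixed large length of the two given rearrangements of $U$, we obtain $2n$ rearrangements $f_{e,j}\colon U\to U$ with pairwise disjoint images, where $e\in\{0,1\}$ and $1\leq j\leq n$. For each $e$, the map given by $f_{e,j}\circ g_j\inv$ on $X_j$ is a rearrangement of $X$. These two maps have disjoint images in $U$.
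\end{proof}

We now set up the construction. It depends on the following data:

\begin{itemize}
\item a countable subgroup $\Gamma<G$;
\item a finite set $S\se\Gamma$ which is \textbf{free}, in the sense that distinct positive words in $S$, the empty word included, represent distinct elements of $\Gamma$;
\item a non-empty compact set $Q\se\Omega$ and an element $h\in G$.
\end{itemize}

We write $P=Q\cup hQ$.

\begin{defn}
A \textbf{gate} is a closed set $W\se Q$ such that for every $y\in P$ there are at least two elements $s\in S$ with $sy\in W$. Given a sequence of gates $(W_t)_{t\geq 1}$, we define
$$Y_0=P,\kern10mm Y_t=W_t\cap SY_{t-1},\kern10mm Z=\bigcap_{n\geq 1}\ \overline{\bigcup_{t\geq n}Y_t}$$
and we call $Z$ the \textbf{limit set} of the sequence.
\end{defn}

For $t\geq 1$, each $Y_t$ is a non-empty compact subset of $Q$. Hence so is $Z$.

\begin{prop}\label{prop:seed}
Suppose that the limit set of some sequence of gates satisfies
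$$Z\cap h\inv\gamma h Z=\varnothing\kern10mm\forall\,\gamma\in\Gamma\setminus\{1\}.$$
Then $\Omega$ contains a compact Borel paradoxical set.
\end{prop}

\begin{proof}
Define compact sets $K_0=hZ$ and $K_t=W_t\cap SK_{t-1}$, and put
$$U=\bigcup_{t\geq 0}K_t,\kern10mm X=U\cup Z.$$
Since $K_0\se P$, we have $K_t\se Y_t$ for all $t$. Consider a sequence in $X$. Either it has a subsequence lying in one of the compact sets $Z,K_0,K_1,\ldots$, or it has a subsequence of points $y_n\in Y_{t_n}$ with $t_n\to\infty$. In the second case it accumulates at a point of $Z$. Thus $X$ is compact.

By assumption, the sets $\gamma K_0$ for $\gamma\in\Gamma$ are pairwise disjoint. Since $S$ is free, so are the images of $K_0$ under distinct positive words. As $K_t\se S^tK_0$, this has two consequences: the sets $K_t$ are pairwise disjoint, and the sets $sU$ for $s\in S$ are pairwise disjoint.

Fix an order on $S$. A point $y\in U$ lies in a unique $K_t$. Let $s_0(y)$ and $s_1(y)$ be the first and the second element $s\in S$ for which $sy\in W_{t+1}$, and define $f_e(y)=s_e(y)y$. This point belongs to $K_{t+1}$, and the functions $s_e\colon U\to S$ are Borel.

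Suppose $f_e(y)=f_{e'}(y')$. Since the sets $sU$ are disjoint, we have $s_e(y)=s_{e'}(y')$. It follows that $y=y'$ and then that $e=e'$. Thus $f_0$ and $f_1$ are rearrangements of $U$ with disjoint images in $U$. Finally, $X\se U\cup h\inv U$, and Lemma~\ref{lem:dom} applies.
\end{proof}

The hypothesis of Proposition~\ref{prop:seed} consists of countably many conditions, one for each $\gamma$. Each condition will be enforced by a gate of its own, used along its own set of times. The next lemma provides these sets.

\begin{lem}\label{lem:times}
There are pairwise disjoint periodic sets $T_1,T_2,\ldots\se\ZZ$ with $T_n-T_n=\ZZ$ for all $n$.
\end{lem}

\begin{proof}
We construct $T_n$ inductively, with density less than $2^{-n-1}$. The complement $R$ of the sets already constructed has some period $p$ and has density greater than $1/2$. For an integer $m\geq 1$, consider
$$B=m\ZZ\ \cup\ \big(\{0,\ldots,m-1\}+m^2\ZZ\big).$$
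This periodic set has density at most $2/m$ and satisfies $B-B=\ZZ$. Define
$$T_n=\{r+pb:\ r\in R,\ 0\leq r<p,\ b\in B\}.$$
This is a periodic subset of $R$ of density at most $2/m$, which is small enough for large $m$. Given $d\in\ZZ$, the sets $R$ and $R+d$ meet because of their density. Hence $d=r-r'+pc$ with $r,r'\in R\cap[0,p)$ and $c\in\ZZ$. Writing $c$ as a difference of two elements of $B$, we find $d\in T_n-T_n$.
\end{proof}

The condition $T_n-T_n=\ZZ$ allows us to compare any two points of $Z$. By a \textbf{past of length $L$} of a point $y$ we mean a sequence $y_0=y,y_1,\ldots,y_L$ in $Q$ with $y_{r-1}\in Sy_r$ for $1\leq r\leq L$.

\begin{lem}\label{lem:past}
Let $T\se\ZZ$ have period $q$ and satisfy $T-T=\ZZ$. Suppose that $W_t$ is the same gate $W$ for all positive $t\in T$. Let $j\in\ZZ$ and $L=2|j|+2q$.

Then any $y,y'\in Z$ have pasts $(y_r)$, $(y'_r)$ of length $L$ such that
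$$0\leq r\leq L,\kern7mm 0\leq r-j\leq L,\kern7mm y_r\in W,\kern7mm y'_{r-j}\in W$$
all hold for at least two values of $r$.
\end{lem}

\begin{proof}
The point $y$ is a limit of points of $Y_{t_n}$ with $t_n>L$. The $n$th of these points has a past of length $L$ whose $r$th term lies in $Y_{t_n-r}\se W_{t_n-r}$. After passing to a subsequence, all $t_n$ are congruent modulo $q$ to one integer $t$, and all these pasts use the same sequence of elements of $S$. In the limit, we obtain a past of $y$ with $y_r\in W$ whenever $t-r\in T$. In the same way we obtain an integer $t'$ and a past of $y'$ with $y'_r\in W$ whenever $t'-r\in T$.

Choose $\tau,\tau'\in T$ with $\tau'-\tau=t'-t+j$. If $r\equiv t-\tau$ modulo $q$, then $t-r\equiv\tau$ and $t'-(r-j)\equiv\tau'$. Two such integers $r$ satisfy $|j|\leq r<|j|+2q$, and both have the required properties.
\end{proof}

\section{The plane}\label{sec:plane}
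We need gates whose effect remains visible for a long time, whichever branch is followed afterwards. They will be defined by characters.

Let $\FF$ be $\RR$ or $\CC$, and let $\sO$ be $\ZZ$ or $\ZZ[\ii]$ accordingly. (The real case is only needed in Section~\ref{sec:Lie}.) A \emph{character} is a continuous additive homomorphism $\chi\colon\FF\to\RR/\ZZ$, and $\|\cdot\|$ denotes the distance to zero in $\RR/\ZZ$. We use Kronecker's theorem in the following form: if $v_1,\ldots,v_n\in\FF$ are linearly independent over $\QQ$, then the points $(\chi(v_1),\ldots,\chi(v_n))$ are dense in $(\RR/\ZZ)^n$ as $\chi$ ranges over all characters.

\begin{lem}\label{lem:char}
Let $\kk$ be a subfield of $\FF$ containing $\sO$ and let $w\in\FF\setminus\kk$. Let $M\se\kk$ be a finite set which contains $1$ and is linearly independent over $\sO$. Let $D\se\sO$ be finite and let $L\geq 1$. Then there is a character $\chi$ such that:
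\begin{enumerate}[label=(\roman*)]
\item for every $z\in\FF$ there is $n\in\{0,\ldots,9\}$ with $\|\chi(z+n)\|\leq 1/10$;\label{ch:gate}
\item $\|\chi(ma)\|\leq 1/(40L)$ for all $m\in M\setminus\{1\}$ and $a\in D$;\label{ch:small}
\item $\|\chi(mw)\|>1/4$ for all $m\in M$.\label{ch:large}
\end{enumerate}
\end{lem}

\begin{proof}
Consider the numbers $m$ and $mw$ for $m\in M$, together with the numbers $\ii m$ if $\FF=\CC$. An integral relation among them has the form $p+p'w=0$ with $p,p'\in\kk$. Since $w\notin\kk$, this forces $p=p'=0$, and the relation is trivial by the assumption on $M$. These numbers are therefore linearly independent over $\QQ$.

By Kronecker's theorem, we can make $\chi$ arbitrarily close to $1/10$ at $1$, to $1/2$ at every $mw$, and to $0$ at all the other numbers. A good enough approximation gives~\ref{ch:small} and~\ref{ch:large}. It also gives~\ref{ch:gate}, because one of the ten points $\chi(z)+n/10$ is within $1/20$ of zero.
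\end{proof}

We write
$$Q_0=\{z\in\FF:\ |\re z|\leq 15,\ |\im z|\leq 15\},\kern10mm W(\chi)=\{z\in Q_0:\ \|\chi(z)\|\leq 1/10\}.$$
Every coset of $\sO$ in $\FF$ contains thirty consecutive points $z,z+1,\ldots,z+29$ of $Q_0$. Hence, if $\chi$ satisfies~\ref{ch:gate}, every coset meets $W(\chi)$ in at least three points. In particular:
\begin{equation}\label{eq:two}
\text{for every $z\in\FF$, there are at least two non-zero $a\in\sO$ with $z+a\in W(\chi)$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
We take $\Omega=\FF=\CC$ and $Q=Q_0$. Fix a transcendental number $u$ of modulus one and let $\kk=\QQ(\ii,u)$. Let $\Gamma$ be the countable group of isometries
$$\gamma(z)=u^jz+p\kern10mm(j\in\ZZ,\ p\in\kk).$$
Choose $v\notin\kk$, and then $\omega\notin\kk(v)$ of modulus one. Define $h(z)=\omega z+v$. For $\gamma$ as above, we have
\begin{equation}\label{eq:conj}
h\inv\gamma h(z)=u^jz+w,\kern10mm\text{where }\ w=\omega\inv\big(p+(u^j-1)v\big).
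\end{equation}
If $\gamma\neq 1$, then $p+(u^j-1)v$ is a non-zero element of $\kk(v)$. Therefore $w\notin\kk(v)$, and in particular $w\notin\kk$.

Recall that $P=Q\cup hQ$. Let $D$ be the finite set of non-zero Gaussian integers in $Q-uP$, and let $S$ consist of the maps $z\mapsto uz+a$ with $a\in D$. A positive word of length $t$ in $S$ represents the map
$$z\mapsto u^tz+a_1u^{t-1}+\cdots+a_t,$$
where $a_1,\ldots,a_t$ correspond to its letters. Since $u$ is transcendental, $S$ is free. By~\eqref{eq:two}, the set $W(\chi)$ is a gate whenever $\chi$ satisfies~\ref{ch:gate}. Taking $\chi=0$ shows that $Q$ is a gate.

\medskip
Enumerate $\Gamma\setminus\{1\}$ as $\gamma_1,\gamma_2,\ldots$ and let $j_n,w_n$ correspond to $\gamma_n$ as in~\eqref{eq:conj}. Let $T_n$ be given by Lemma~\ref{lem:times}, let $q_n$ be a period of $T_n$, and put $L_n=2|j_n|+2q_n$. Lemma~\ref{lem:char}, applied to $w_n$, $D$, $L_n$ and
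$$M_n=\{u^{-r}:\ 0\leq r\leq L_n\},$$
provides a character $\chi_n$. We set $W_t=W(\chi_n)$ if $t\in T_n$, and $W_t=Q$ if $t$ belongs to no $T_n$. Let $Z$ be the limit set of this sequence of gates.

\medskip
It remains to check the hypothesis of Proposition~\ref{prop:seed}. Fix $n$ and drop it from the notation. Suppose that there are $z,z'\in Z$ with
$$z=u^jz'+w.$$
Take pasts $(z_r)$, $(z'_r)$ and an index $r$ as in Lemma~\ref{lem:past}. We have $z_{\ell-1}=uz_\ell+a_\ell$ with $a_\ell\in D$, and therefore
$$u^{-r}z\ =\ z_r+\sum_{\ell=1}^{r}u^{-(r-\ell+1)}a_\ell.$$
Here $z_r\in W(\chi)$. The sum has at most $L$ terms, and every power of $u$ occurring in it lies in $M\setminus\{1\}$. Thus~\ref{ch:small} gives
$$\|\chi(u^{-r}z)\|\ \leq\ \frac1{10}+\frac1{40}\ =\ \frac18.$$
The same computation for $z'$ at the index $r-j$ gives $\|\chi(u^{j-r}z')\|\leq 1/8$. Since $u^{-r}w=u^{-r}z-u^{j-r}z'$, we obtain $\|\chi(u^{-r}w)\|\leq 1/4$. This contradicts~\ref{ch:large}.
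\end{proof}

\begin{scholium}
The pieces are of low Borel complexity. In Proposition~\ref{prop:seed}, the level sets of $s_0$ and $s_1$ are $\sigma$-compact, and having $\sigma$-compact pieces is preserved under composition. If we use the partition $X=Z\sqcup(U\setminus Z)$ in Lemma~\ref{lem:dom}, both rearrangements of $X$ therefore have $\sigma$-compact pieces. Being the members of a finite partition of a compact set, these pieces are simultaneously $F_\sigma$ and $G_\delta$.
\end{scholium}

\section{Translates and fractions}
In this section, $X$ is the set of Theorem~\ref{thm:plane} and $G$ is the group of orientation-preserving isometries of the plane. This group is metabelian and hence amenable. For amenable groups, the translate property is known to imply the existence of an invariant measure; see~\cite[\S\,1]{Greenleaf}, \cite{Rosenblatt} and the discussion in~\cite{Monod}. The first half of the following proof is a counting version of that fact.

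\begin{proof}[Proof of Theorem~\ref{thm:translate}]
There are four rearrangements $f_1,\ldots,f_4\colon X\to X$ with pairwise disjoint images. Write $f_e(x)=s_e(x)x$, where $s_e(x)$ belongs to a finite set $\Sigma\se G$. By F{\o}lner's criterion, there is a non-empty finite set $\Phi\se G$ with $|\Sigma\Phi|\leq 2|\Phi|$.

Fix a point $y$ of the plane and consider the map
$$\{1,2,3,4\}\times\{g\in\Phi: gy\in X\}\longrightarrow\{g'\in\Sigma\Phi: g'y\in X\},\kern7mm (e,g)\longmapsto g'=s_e(gy)g.$$
It is injective. Indeed, the point $g'y=f_e(gy)$ determines $e$ and $gy$, hence $s_e(gy)$, and then $g'$ determines $g$. Since $y$ was arbitrary,
$$4\sum_{g\in\Phi}\one_{g\inv X}\ \leq\ \sum_{g\in\Sigma\Phi}\one_{g\inv X}.$$
Put $N=|\Sigma\Phi|$. The left hand side has at least $2N$ terms, counted with multiplicity, and we discard the excess. This proves the first statement.

\smallskip
Suppose now that $\mu$ is a measure as in the second statement. For a non-empty set $I\se\{1,\ldots,3N\}$, the intersection $\bigcap_{j\in I}X_j$ is congruent to a closed subset of $X$. It therefore has a well-defined mass $m(I)$. Define
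$$\nu(I)=\sum_{J\supseteq I}(-1)^{|J\setminus I|}\,m(J).$$
Let $A_I$ be the set of points that belong to $X_j$ precisely for $j\in I$. If we transport $\mu$ to any $X_j$ with $j\in I$, then inclusion--exclusion shows that $A_I$ has measure $\nu(I)$. Hence $\nu(I)\geq 0$, with $\nu(I)=0$ if $A_I$ is empty, and $\sum_{I\ni j}\nu(I)=1$ for every $j$. Evaluating the first statement on each non-empty $A_I$, we conclude that
$$2N=\sum_I\nu(I)\,\big|\{j\in I: j\leq 2N\}\big|\ \leq\ \sum_I\nu(I)\,\big|\{j\in I: j>2N\}\big|=N,$$
which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:b}]
By Lemma~\ref{lem:onto}, there is a partition of $X$ into Borel sets $B_1,\ldots,B_k$ which can be reassembled by isometries into exactly two copies of $X$. Let $E=X\times\{1,\ldots,2k\}$. We give each sheet $X\times\{j\}$ the Euclidean metric, and we put points of different sheets at distance $\operatorname{diam}X$. This makes $E$ a compact metric space. Define $A=\bigcup_{j=1}^kB_j\times\{j\}$.

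Given $k\leq n\leq 2k$, group the sheets into $n$ blocks of one or two sheets each, and index the blocks by $\ZZ/n\ZZ$. Whatever its size, the block $c$ has a Borel partition $B_{c,1},\ldots,B_{c,k}$ in which $B_{c,j}$ is congruent to $B_j$. The $n$ sets
$$A_c=\bigcup_{j=1}^kB_{c+j,\,j}\kern10mm(c\in\ZZ/n\ZZ)$$
partition $E$. Since $n\geq k$, the $k$ parts of $A_c$ lie in different blocks. Points of different parts are thus at distance $\operatorname{diam}X$, just as in $A$. Hence $A_c$ is congruent to $A$.
\end{proof}

\section{Lie groups}\label{sec:Lie}
We first treat two families of small solvable groups. For $0\neq\kappa\in\FF$, let $G_\kappa$ be the set $\FF\times\RR$ with the group law
$$(b,\delta)\,(z,x)=(e^{\kappa\delta}z+b,\ x+\delta).$$
Multiplying $\kappa$ by a non-zero real number does not change the isomorphism type of $G_\kappa$.

\begin{prop}\label{prop:kappa}
The group $G_\kappa$ contains a compact Borel paradoxical set.
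\end{prop}

The new difficulty is that the coordinate $x$ must stay bounded. We achieve this by letting it follow an irrational rotation modulo one.

\begin{proof}
Write $\lambda(\delta)=e^{\kappa\delta}$; this function has countable fibres. We can therefore rescale $\kappa$ and choose $0<\alpha<1$ so that $\lambda(1)$ and $\lambda(\alpha)$ are algebraically independent. Then $\alpha$ is irrational. Let $\Delta=\ZZ+\ZZ\alpha$, and call $j$ the \emph{degree} of the element $l+j\alpha$ of $\Delta$. The family $(\lambda(\delta))_{\delta\in\Delta}$ is linearly independent over $\sO$.

Let $\kk$ be the field generated by $\sO$ and $\lambda(\Delta)$, and let $\Gamma$ be the countable subgroup $\kk\rtimes\Delta$. Choose $v\in\FF\setminus\kk$, and then $0<\sigma<1-\alpha$ with $\lambda(\sigma)\notin\kk(v)$. Put $h=(v,\sigma)$. For $\gamma=(p,\delta)$ in $\Gamma$, we have
$$h\inv\gamma h=(w,\delta),\kern10mm\text{where }\ w=\lambda(\sigma)\inv\big(p+(\lambda(\delta)-1)v\big).$$
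As in the plane, $w\notin\kk$ when $\gamma\neq 1$.

\medskip
Let $Q=Q_0\times[0,1]$ and $P=Q\cup hQ$. Let $D$ be the finite set of non-zero $a\in\sO$ such that $\lambda(\delta)z+a\in Q_0$ for some $(z,x)\in P$ and some $\delta\in\{\alpha,\alpha-1\}$. We take $S=D\times\{\alpha,\alpha-1\}$. A positive word in $S$ has the value
$$(a_t,\delta_t)\cdots(a_1,\delta_1)=\Big(\sum_{\ell=1}^t a_\ell\,\lambda(\delta_{\ell+1}+\cdots+\delta_t),\ \ \delta_1+\cdots+\delta_t\Big).$$
The second coordinate has degree $t$. In the first coordinate, the arguments of $\lambda$ have the distinct degrees $t-\ell$, and the coefficients $a_\ell$ are non-zero. By linear independence, the value determines all $a_\ell$ and all sums $\delta_{\ell+1}+\cdots+\delta_t$ for $0\leq\ell<t$. Hence $S$ is free.

If $(z,x)\in P$, then $0\leq x\leq 2-\alpha$, so that $x+\alpha$ or $x+\alpha-1$ lies in $[0,1]$. Together with~\eqref{eq:two}, this shows that $W(\chi)\times[0,1]$ is a gate whenever $\chi$ satisfies~\ref{ch:gate}. In particular $Q$ is a gate.

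\medskip
Enumerate $\Gamma\setminus\{1\}$. Let $\gamma$ be its $n$th element, write $h\inv\gamma h=(w,\delta)$, and let $j$ be the degree of $\delta$. Let $q$ be a period of $T_n$ and put $L=2|j|+2q$. Apply Lemma~\ref{lem:char} to $w$, $D$, $L$ and the finite set
$$M=\{\lambda(-\theta):\ \theta\in\Delta,\ |\theta|\leq 1,\ 0\leq\deg\theta\leq L\}.$$
With the resulting character $\chi$, we set $W_t=W(\chi)\times[0,1]$ for $t\in T_n$. Having done this for all $n$, we set $W_t=Q$ at the remaining times.

We check the hypothesis of Proposition~\ref{prop:seed} for $\gamma$. Suppose that $(z,x)$ and $(z',x')$ are points of the limit set with
$$z=\lambda(\delta)z'+w,\kern10mm x=x'+\delta.$$
Take pasts $(z_r,x_r)$ and $(z'_r,x'_r)$ as in Lemma~\ref{lem:past}. The numbers $x_r$ and $x'_{r-j}$ lie in $[0,1]$, and both are congruent to $x-r\alpha$ modulo one. They are therefore equal unless $x-r\alpha$ is an integer, which happens for at most one $r$. Since Lemma~\ref{lem:past} provides two indices, we can choose $r$ such that
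$$z_r\in W(\chi),\kern10mm z'_{r-j}\in W(\chi),\kern10mm x_r=x'_{r-j}.$$
Put $m=\lambda(x_r-x)$, which belongs to $M$. From $z_{\ell-1}=\lambda(x_{\ell-1}-x_\ell)z_\ell+a_\ell$ with $a_\ell\in D$, we get
$$mz\ =\ z_r+\sum_{\ell=1}^r\lambda(x_r-x_{\ell-1})\,a_\ell.$$
Each $x_{\ell-1}-x_r$ is an element of $\Delta\cap[-1,1]$ of degree $r-\ell+1$, which is between $1$ and $L$. Thus the multipliers in this sum lie in $M\setminus\{1\}$, and $\|\chi(mz)\|\leq 1/8$ by~\ref{ch:small}.

For $z'$ at the index $r-j$, the corresponding multiplier is $\lambda(x'_{r-j}-x')=m\lambda(\delta)$. Hence also $\|\chi(m\lambda(\delta)z')\|\leq 1/8$. Subtracting, we find $\|\chi(mw)\|\leq 1/4$, contrary to~\ref{ch:large}.
\end{proof}

The second family consists of central extensions of the group of motions of the plane.

\begin{prop}\label{prop:osc}
Let $H$ be a connected Lie group whose Lie algebra $\mathfrak h$ is spanned by elements $\xi,e_1,e_2,c$, where $e_1\neq 0$, the element $c$ is central (possibly zero), and
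$$[\xi,e_1]=e_2,\kern10mm[\xi,e_2]=-e_1,\kern10mm[e_1,e_2]=c.$$
Then $H$ contains a compact Borel paradoxical set.
\end{prop}

\begin{proof}
The quotient $\mathfrak h/\RR c$ is the Lie algebra of the group $\CC\rtimes\mathrm U(1)$ of orientation-preserving isometries of the plane, and this group has trivial centre. The adjoint action on $\mathfrak h/\RR c$ therefore gives a surjection $H\to\CC\rtimes\mathrm U(1)$. Since $H=\exp(\RR e_1+\RR e_2)\exp(\RR c)\exp(\RR\xi)$, the kernel is $\exp(\RR c)\exp(2\pi\ZZ\xi)$. It is central because $\exp(2\pi\ad\xi)$ is the identity. Being a compactly generated abelian Lie group, this kernel has a discrete cocompact subgroup $\Lambda$.

The orbit map $H/\Lambda\to\CC$ is equivariant, surjective and proper. Let $X'$ be the pre-image of the set $X$ of Theorem~\ref{thm:plane}; it is compact. Taking pre-images of the pieces and lifting the isometries to $H$, we obtain two rearrangements $f_0,f_1$ of $X'$ with disjoint images in $X'$.

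Using finitely many local sections of the covering $H\to H/\Lambda$, choose a relatively compact Borel set $U\se H$ which projects bijectively onto $X'$. Transport $f_0$ and $f_1$ to $U$. On a piece where $f_e$ is given by $s\in H$, the transported map sends $y$ to $syd=(ds)y$, where $d$ belongs to the finite set $\Lambda\cap U\inv s\inv U$. The element $d$ is determined by the Borel condition $syd\in U$. Thus $U$ is Borel paradoxical.

The closure $\overline U$ is compact and is contained in $U\Lambda$. It is therefore covered by the translates $dU$ with $d$ in the finite set $\Lambda\cap U\inv\overline U$. We conclude with Lemma~\ref{lem:dom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
The implication \ref{pt:nil}$\Rightarrow$\ref{pt:FPC} is contained in~\ref{M2}. For \ref{pt:FPC}$\Rightarrow$\ref{pt:meas}, apply~\ref{M1} to the indicator function of the compact set. The implication \ref{pt:meas}$\Rightarrow$\ref{pt:para} is clear. We now assume that $G$ is not nilpotent and show that~\ref{pt:para} fails.

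\smallskip
We claim first that the Lie algebra $\mathfrak g$ has a solvable subalgebra which is not nilpotent. Suppose otherwise, and take a Levi decomposition $\mathfrak g=\mathfrak l\ltimes\mathfrak r$. The radical $\mathfrak r$ is then nilpotent, so that $\mathfrak l\neq 0$. The Iwasawa decomposition shows that $\mathfrak l$ must be compact. For $\xi\in\mathfrak l$, the algebra $\RR\xi+\mathfrak r$ is solvable and hence nilpotent. Thus $\ad\xi$ is nilpotent on $\mathfrak r$. It is also semisimple, since $\mathfrak l$ is compact semisimple, and so it vanishes on $\mathfrak r$. The simple factors of $\mathfrak l$ are therefore compact simple ideals of $\mathfrak g$. This contradicts the hypothesis and proves the claim.

\smallskip
Let $\mathfrak s$ be such a subalgebra. By Engel's theorem, there is $\xi\in\mathfrak s$ such that $\ad\xi$ is not nilpotent on $\mathfrak s$, and hence not on the nilpotent ideal $\mathfrak n=[\mathfrak s,\mathfrak s]$ either. Let $\mathfrak n_j$ be the last term of the lower central series of $\mathfrak n$ on which $\ad\xi$ is not nilpotent. Choose an eigenvector $e$ of $\ad\xi$ in the complexification of $\mathfrak n_j$, with eigenvalue $\kappa\neq 0$.

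If $\kappa$ is real, we can take $e$ real. Then $\xi$ and $e$ span the Lie algebra of $G_\kappa$ with $\FF=\RR$.

If $\kappa$ is not real, write $e=e_1-\ii e_2$ with $e_1,e_2\in\mathfrak n_j$. The element $c=[e_1,e_2]$ lies in $\mathfrak n_{j+1}$ and satisfies $[\xi,c]=2\re(\kappa)\,c$. If $\re\kappa\neq 0$, then $c=0$ by the choice of $j$, and $\xi,e_1,e_2$ span the Lie algebra of $G_\kappa$ with $\FF=\CC$.

If finally $\re\kappa=0$, we rescale $\xi$ so that $\kappa=\ii$. Now $[\xi,c]=0$, and therefore $[\xi,[c,e]]=\ii[c,e]$. Since $[c,e]$ lies in the complexification of $\mathfrak n_{j+1}$, it vanishes. Thus $\xi,e_1,e_2,c$ span a Lie algebra as in Proposition~\ref{prop:osc}.

\smallskip
Let $H$ be the connected immersed subgroup of $G$ corresponding to the subalgebra that we have found. In the first two cases, $G_\kappa$ is simply connected and has trivial centre, so that $H\cong G_\kappa$. In all cases, Proposition~\ref{prop:kappa} or~\ref{prop:osc} provides a compact Borel paradoxical subset of $H$. The inclusion $H\to G$ is a continuous injective homomorphism. It maps this set homeomorphically onto a compact Borel paradoxical subset of $G$.
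\end{proof}

\section{Further comments and questions}
\subsection{Review of some other paradoxes}
Polynomials in a transcendental rotation are the device of Mazurkiewicz and Sierpi\'nski~\cite{MS}. The idea of choosing the translations so as to remain in a bounded region goes back to Just~\cite{Just}. Bounded planar paradoxes were studied further by Sherman~\cite{Sherman} and Burke~\cite{Burke}, and Tomkowicz~\cite{Tom24} constructed bounded paradoxical sets for transitive actions of non-supramenable connected Lie groups. What we add is control of the closure. This is the purpose of the gates and of the choice of the seed.

\medskip
Kellerhals, Monod and R{\o}rdam~\cite{KMR} showed that every countable non-supramenable group acts on the non-compact locally compact Cantor set in such a way that all non-empty compact open sets are paradoxical, with open pieces. By Mycielski's theorem, such an action cannot preserve a compatible metric. For the same reason, the pieces in Theorem~\ref{thm:plane} cannot be relatively open both before and after they are moved. They are all Lebesgue null, since $X$ has no invariant measure.

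\subsection{Questions and problems}
The proof of Theorem~\ref{thm:Lie} gives a compact Borel paradoxical set in every connected Lie group that is not locally the direct product of a compact group and a nilpotent group. It relies on the characters of an abelian normal subgroup and says nothing about the first remaining case.

\begin{question}
Does $\mathrm{SO}(3)$ contain a compact set which is Borel paradoxical under left translation? Does the two-sphere contain one under rotations?
\end{question}

Transcendence is used in an essential way in Lemma~\ref{lem:char}. We do not know what happens for the group generated by $z\mapsto z+1$ and the rotation by $(3+4\ii)/5$.

\begin{problem}
Determine the groups of isometries of the plane under which some compact set is Borel paradoxical.
\end{problem}

Finally, the space in Corollary~\ref{cor:b} is made of several sheets, and our construction of $X$ makes no attempt at connectedness.

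\begin{question}
Can the space of Corollary~\ref{cor:b} be found in the plane? Is there a connected compact Borel paradoxical subset of the plane?
\end{question}

\end{document}
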